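\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=3cm,right=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{notn*}{Notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\db}{\bar\partial}

\title{A nonabelian Lefschetz $(1,1)$ theorem for families of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the Lefschetz $(1,1)$ theorem, Hodge theory decides which homology classes on a projective surface are algebraic. We show that for sections of a family of hyperbolic curves it also decides which homotopy classes are. For a continuous section of a Kodaira fibration, the norm of the $(2,0)$-part of its class converges along every residual tower of \'etale neighbourhoods. Either the section is homotopic to an algebraic one, or the limit is positive and the associated infinite covering is a hyperconvex Stein surface. For an arbitrary smooth projective family of curves of genus at least two, we deduce that a splitting of the sequence of fundamental groups is geometric if and only if it respects the nonabelian Hodge structure, and that local systems with finite monodromy suffice to test this.
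\end{abstract}

\maketitle

\section{Introduction}

Hodge theory places a structure on the cohomology of a projective variety, and one of its purposes is to recognize the topological objects that come from algebraic geometry. The basic instance is the theorem of Lefschetz that an integral class of type $(1,1)$ is the class of a divisor. Nonabelian Hodge theory places a structure of the same nature on the fundamental group. Simpson constructed it for projective varieties \cite{Simp92} and for punctured curves \cite{Simp90}, by matching local systems with Higgs bundles. Huang, Kydonakis, Sun and Zhao \cite{HKSZ} used parahoric torsors to extend the correspondence on punctured curves to all complex reductive groups.

With the structure available, one wants to know what it recognizes. Since the fundamental group sees homotopy classes where cohomology sees homology classes, a nonabelian counterpart of the theorem of Lefschetz should say that a homotopy class compatible with Hodge theory contains an algebraic map. The natural test case is a smooth projective family $f\colon X\to B$ of curves of genus $g\geq2$. Every algebraic section splits the sequence
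\begin{equation}\label{eq ses}
1\to\pi_1(X_b)\to\pi_1(X)\to\pi_1(B)\to1,
\end{equation}
and the problem is to characterize the splittings that arise in this way. This is the complex form of the section problem of Grothendieck, with Hodge theory in the role of the Galois group. We solve it in this article.

\subsection{Examples}
Two examples show that neither topology alone nor the classical $(1,1)$ condition is enough.

\subsection*{\textbf{Kodaira fibrations}}
Lee and Serv\'an \cite[Appendix]{Xu} construct Kodaira fibrations with splittings of \eqref{eq ses} that come from no algebraic section. Xu \cite{Xu} deduces that the sequence can split even when there is no algebraic section at all.

\subsection*{\textbf{Graphs}}
Let $\Sigma$ be a curve of genus at least two and let $\phi$ represent a nontrivial element of its Torelli group. The graph of $\phi$ is a section of $\Sigma\times\Sigma\to\Sigma$ homologous to the diagonal, so its class has type $(1,1)$. It is not homotopic to an algebraic section, because $\mathrm{Aut}(\Sigma)$ acts faithfully on $H^1(\Sigma)$. To see an obstruction, one has to pass to finite coverings.

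\subsection{Main Results}
Let $s$ be a continuous section of $f$. It gives a decomposition $\pi_1(X)=\Gamma\rtimes\Lambda$, with $\Gamma=\pi_1(X_b)$ and $\Lambda=\pi_1(B)$. We attach the following objects to it (see \S\ref{sect cov}):
\begin{itemize}
\item a \emph{tower} of finite \'etale coverings $X_n\to X$, given by subgroups $\Gamma_n\rtimes\Lambda$ with $\bigcap_n\Gamma_n=1$, and the lifts $s_n\colon B\to X_n$ of $s$;
\item the classes $[s_n]\in H^2(X_n,\mathbb{Z})$ dual to $s_n(B)$;
\item the \emph{limit covering} $Y\to X$, given by the subgroup $\Lambda$;
\item when $B$ is a curve, the $L^2$-norm $\delta_n(s)$ of the $(2,0)$-part of $[s_n]$, and the largest period $\delta_\infty(s)$ along $s$ of a holomorphic $2$-form on $Y$ of $L^2$-norm at most one.
\end{itemize}
Our first result says that one real number is a complete obstruction to algebraicity.

\begin{thm}[\S\ref{subsect Kodaira}]\label{thm A}
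Let $f\colon X\to B$ be a Kodaira fibration and let $s$ be a continuous section. Then $\lim_{n\to\infty}\delta_n(s)=\delta_\infty(s)$ for every tower, and exactly one of the following holds:
\begin{enumerate}
\item[(a)] $s$ is homotopic to an algebraic section, whose lift is the only compact curve in $Y$, and $\delta_\infty(s)=0$;
\item[(b)] $Y$ is a hyperconvex Stein surface, and $\delta_\infty(s)>0$.
\end{enumerate}
\end{thm}

Thus the classes $[s_n]$ need not be known to be algebraic. It suffices that they be asymptotically of type $(1,1)$. The second result covers all families, isotrivial or not, over a base of any dimension. We write $\pi_1^{\rm alg}$ for the complex pro-algebraic completion of the fundamental group. It carries Simpson's action of $\C^*$, which rescales Higgs fields \cite[\S6]{Simp92}.

\begin{thm}[\S\ref{subsect base} and \S\ref{subsect Cstar}]\label{thm B}
Let $B$ be a connected smooth projective variety, let $f\colon X\to B$ be a smooth projective family of curves of genus at least two, and let $s$ be a continuous section. The following are equivalent:
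\begin{enumerate}
\item $s$ is homotopic to an algebraic section;
\item for some tower, all the classes $[s_n]$ have type $(1,1)$;
\item for every local system $\mathbb V$ on $X$ with finite monodromy, $s^*\colon H^*(X,\mathbb V)\to H^*(B,s^*\mathbb V)$ preserves Hodge types;
\item after a homotopy of $s$, the map $s_*\colon\pi_1^{\rm alg}(B,b)\to\pi_1^{\rm alg}(X,s(b))$ is $\C^*$-equivariant.
\end{enumerate}
The algebraic section is unique, unless $X$ is a product and $s$ is homotopic to a constant section.
\end{thm}

In \S\ref{sect appl} we give three consequences: a criterion for a map to a curve to be homotopic to a morphism, a version for punctured fibres, and the semiregularity of every algebraic section of a Kodaira fibration in a suitable finite covering.

\subsection{Relation to Previous Works}
The closest results are those of Wang and Xu. Wang \cite{Wang} formulates an anabelian conjecture in terms of the $\C^*$-action on $\pi_1^{\rm alg}$, and proves the analogue of Mochizuki's theorem for projective hyperbolic curves, together with a version for ball quotients. In our language, maps to a fixed curve are sections of a constant family. Xu \cite{Xu} poses topological and Hodge-theoretic section questions for Kodaira fibrations and proves injectivity statements for both. The uniqueness in Theorem \ref{thm B} is a form of the rigidity theorem of Imayoshi and Shiga \cite{IS}. What is new here is existence, for families that vary in moduli and under a hypothesis involving only finite coverings. Neighbourhoods and cycle classes of sections come from the arithmetic theory; see \cite{EW,Stix}.

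Flat disc bundles were studied by Diederich and Ohsawa \cite{DO}, and Takakura \cite{Tak} shows that a locally trivial ball bundle over a compact Riemann surface is Stein exactly when it has no holomorphic section. For a Kodaira fibration we have no flat structure on $Y\to B$ to work with. In its place we adapt the second variation of geodesic length \cite{Wol,AS} to arcs with moving ends. The use of a negative power of length as a bounded exhaustion follows Yeung \cite{Yeung}.

For towers of Galois coverings, the convergence of Bergman kernels and of harmonic forms goes back to Kazhdan and L\"uck; see \cite{McM,BSW,Luck}. Our coverings $X_n\to X$ are Galois only along the fibres, and \S\ref{sect approx} deals with this difficulty. One step there adapts Gromov's $L^2$ version of the Castelnuovo--de Franchis argument \cite{Gromov}.

We do not treat families with singular fibres or splittings of profinite fundamental groups. Nor do we address Xu's question on abstract functors between categories of variations of mixed Hodge structure.

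\subsection{Organization of the Paper}
The coverings $X_n$ and $Y$ are introduced in \S\ref{sect cov}. In \S\ref{sect convex} we construct a bounded plurisubharmonic exhaustion of $Y$ and derive the alternative of Theorem \ref{thm A}. In \S\ref{sect approx} we show that square-integrable holomorphic $2$-forms on $Y$ are limits of holomorphic forms on the $X_n$. The main theorems are proved in \S\ref{sect main}, and \S\ref{sect appl} contains the applications.

\subsection*{\textbf{Terminology.}}
Families of curves have connected fibres. A \emph{Kodaira fibration} is a non-isotrivial smooth projective family of curves of genus at least two over a smooth projective curve. A Stein manifold is \emph{hyperconvex} if it has a continuous negative plurisubharmonic function $\psi$ with $\{\psi\le t\}$ compact for all $t<0$.

\begin{notn*}
The three levels of coverings are denoted as follows.
\begin{center}
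\begin{tabular}{lccc}
Space: & $X$ & $X_n$ & $Y$\\
\hline
Fundamental group: & $\Gamma\rtimes\Lambda$ & $\Gamma_n\rtimes\Lambda$ & $\Lambda$\\
Fibre over $b$: & $X_b$ & $X_{n,b}$ & $\D_b$\\
Projection to $B$: & $f$ & $f_n$ & $f$\\
Section: & $s$ & $s_n$ & $s$\\
\hline
\end{tabular}
\end{center}
\end{notn*}

\section{Sections and Their Coverings}\label{sect cov}

Let $f\colon X\to B$ be as in Theorem \ref{thm B}. The sequence \eqref{eq ses} is exact because $\Gamma$ has trivial centre. As the fibres are aspherical, homotopy classes of sections correspond to $\Gamma$-conjugacy classes of splittings. We fix a section $s$, which we may assume to be $C^\infty$. Through $s$, the group $\Lambda$ acts on $\Gamma$.

\begin{defn}
A \emph{neighbourhood} of $s$ is a connected finite \'etale covering of $X$ together with a lift of $s$. A \emph{tower} is the sequence of neighbourhoods $(X_n,s_n)$ given by $\Gamma_n\rtimes\Lambda$, where $(\Gamma_n)$ is a decreasing sequence of $\Lambda$-stable normal subgroups of finite index in $\Gamma$ with trivial intersection. We put $G_n=\Gamma/\Gamma_n$ and $N_n=|G_n|$.
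\end{defn}

Taking for $\Gamma_n$ the intersection of all subgroups of index at most $n$ gives a tower that dominates every neighbourhood. The fibre $\D_b$ of $Y\to B$ is the universal covering of $X_b$, hence a disc.

\begin{lem}\label{lem basic}
\begin{enumerate}
\item The section $s$ is homotopic to an algebraic section if and only if $Y\to B$ has a holomorphic section.
\item Towers, limit coverings and the classes $[s_n]$ commute with base change. In particular, condition {\rm(2)} of Theorem \ref{thm B} is stable under base change.
\item Every compact subset of $Y$ embeds in $X_n$ for large $n$.
\item If $\Lambda$ acts trivially on $\Gamma$, then $X=B\times X_b$, $Y=B\times\D_b$, and $s$ is homotopic to a constant section. If $\Lambda$ has finite image in $\mathrm{Aut}(\Gamma)$, then $f$ is isotrivial.
\end{enumerate}
\end{lem}

\begin{proof}
Sections homotopic to $s$ lift to $Y$, and all sections of $Y$ are homotopic because its fibres are contractible. With GAGA this gives (1). Part (2) follows from the definitions. Part (3) holds because the injectivity radius of $X_{n,b}$ tends to infinity uniformly in $b$.

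If $\Lambda$ acts trivially, the family is induced by a holomorphic map from $B$ to Teichm\"uller space, which is constant. Then $s$ is the graph of a map $B\to X_b$ that sends $\Lambda$ to the trivial centre of $\Gamma$. The last assertion follows by finite \'etale base change.
\end{proof}

\begin{defn}
Suppose that $B$ is a curve. For a holomorphic $2$-form put $\|\varpi\|^2=\int\varpi\wedge\bar\varpi$, and define
\[
\delta_n(s)=\sup\Big\{\Big|\int_Bs_n^*\varpi\Big| : \varpi\in H^0(X_n,K_{X_n}),\ \|\varpi\|\le1\Big\}.
\]
Define $\delta_\infty(s)$ by the same formula with $Y$ in place of $X_n$.
\end{defn}

By Poincar\'e duality, $\delta_n(s)$ is the norm of the $(2,0)$-part of $[s_n]$. These numbers depend only on the homotopy class of $s$, and they vanish if $s$ is holomorphic.

\section{Convexity of the Limit Covering}\label{sect convex}

In this section $B$ is a curve. We compute the Levi form of the fibrewise distance to $s$. The formula first shows that compact curves in $Y$ are sections, and then yields a bounded exhaustion of $Y$.

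\subsection{Local Study}
In holomorphic coordinates $(z,b)$, write the hyperbolic metric of the fibres as $e^\lambda|dz|^2$, normalized by $\lambda_{z\bar z}=e^\lambda$. Put
\[
a=-e^{-\lambda}\lambda_{b\bar z},\qquad \xi=\partial_b+a\partial_z,\qquad \mu=a_{\bar z},\qquad \kappa=\lambda_{b\bar b}-e^\lambda|a|^2.
\]
The vector field $\xi$ is the horizontal lift of $\partial_b$, and $\mu$ is the harmonic Beltrami differential representing the Kodaira--Spencer class. From the definitions,
\begin{equation}\label{eq KE}
a_z+\lambda_za+\lambda_b=0,\qquad
\partial\db\lambda=e^\lambda(dz-a\,db)\wedge(d\bar z-\bar a\,d\bar b)+\kappa\,db\wedge d\bar b.
\end{equation}
We use Schumacher's equation $\kappa-e^{-\lambda}\kappa_{z\bar z}=|\mu|^2$ on each fibre \cite{Sch}. The Green kernel of the operator on the left has a positive lower bound over our compact family, and the sup norm and $L^2$-norm of harmonic Beltrami differentials are uniformly equivalent. Hence there is $c>0$ with
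\begin{equation}\label{eq kappa}
\kappa\ge 2c\,\sup_{X_b}|\mu|^2\quad\text{on }X_b.
\end{equation}

Let $L(y)$ be the distance in $\D_{f(y)}$ from $s(f(y))$ to $y$. It is a proper function on $Y$, smooth away from $s(B)$. Take a holomorphic germ $\tau\mapsto y(\tau)$ in $Y\setminus s(B)$ and put $\ell=L(y(0))$. We pull the family back by $b(\tau)=f(y(\tau))$, so that $a,\mu,\kappa$ now refer to the parameter $\tau$.

Let $u(t,\tau)$, $0\le t\le\ell$, be the geodesic of constant speed from $s(b(\tau))$ to $y(\tau)$, and consider the vertical vector fields
\[
V=u_\tau-a,\qquad W=u_{\bar\tau}.
\]
Note that $W(\ell,\tau)=0$. Let $\nabla=d+\partial\lambda$ be the Chern connection of the vertical tangent bundle. At $\tau=0$ we use the parallel unit frame $u_t$ to regard $V,W,\mu$ as complex functions of $t$, and we set $Z=V-\overline W$.

\begin{lem}\label{lem Levi}
At $\tau=0$, the function $L(y(\tau))$ satisfies
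\begin{align*}
L_\tau&=\frac12\int_0^\ell(Z'+\mu)\,dt-\overline{W(0)},\\
L_{\tau\bar\tau}&=\int_0^\ell\Big(\frac14|Z'+\mu|^2+\frac12|Z|^2+\frac12\kappa\Big)dt-\mathrm{Re}\,(\nabla_\tau W)(0).
\end{align*}
\end{lem}

\begin{proof}
The first identity in \eqref{eq KE} gives
\[
\nabla_\tau u_t=\nabla_tV+\mu\bar u_t,\qquad\nabla_{\bar\tau}u_t=\nabla_tW.
\]
The curvature of $\nabla$ is $-\partial\db\lambda$, so at $\tau=0$ the second identity gives
\[
[\nabla_\tau,\nabla_{\bar\tau}]=-(|V|^2-|W|^2+\kappa),\qquad[\nabla_\tau,\nabla_t]=-(V-\overline W).
\]
We differentiate $|u_t|^2=L^2/\ell^2$. The first derivative is
\begin{equation}\label{eq first}
2L_\tau/\ell=V'+\mu+\overline W{}',
\end{equation}
and integration in $t$ gives the first formula. The second derivative is
\begin{align*}
\frac{2L_{\tau\bar\tau}}{\ell}+\frac{2|L_\tau|^2}{\ell^2}
&=|V'+\mu|^2+|W'|^2+2\,\mathrm{Re}\,\nabla_\tau\nabla_tW+|V|^2-|W|^2+\kappa\\
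&=|V'+\mu|^2+|W'|^2+2\,\mathrm{Re}\,(\nabla_\tau W)'+|Z|^2+\kappa.
\end{align*}
By the parallelogram law and \eqref{eq first},
\[
|V'+\mu|^2+|W'|^2=2|L_\tau|^2/\ell^2+\tfrac12|Z'+\mu|^2.
\]
Substituting this and integrating in $t$ gives the second formula.
\end{proof}

\subsection{Compact Curves}

\begin{lem}\label{lem unique}
If $\Lambda$ acts nontrivially on $\Gamma$, then $Y\to B$ has at most one holomorphic section. If $\Lambda$ has infinite image in $\mathrm{Aut}(\Gamma)$, then $Y$ contains at most one compact curve, and such a curve is a section.
\end{lem}

\begin{proof}
Let $\sigma_0\ne\sigma_1$ be holomorphic sections, and apply Lemma \ref{lem Levi} with $s=\sigma_0$ and $y=\sigma_1$. The boundary term vanishes, so the distance between the two sections is subharmonic on $B$. It is therefore a positive constant, and $\kappa$ and $Z$ vanish along the connecting geodesics.

By \eqref{eq kappa} the family is isotrivial, so $Y$ is a flat disc bundle. The vanishing of $Z$ at the two ends says that both sections are flat. The holonomy then fixes two points of the disc and is trivial. Since $\Lambda$ acts on $\Gamma\subset\mathrm{Aut}(\D_b)$ through conjugation by the holonomy, this action is trivial as well.

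For the second assertion, every compact curve in $Y$ dominates $B$. Given two curves, or one of degree greater than one, take a component of their fibre product that is not the diagonal. Over its normalization $B'$ we get two different sections. The image of $\pi_1(B')$ has finite index in $\Lambda$ and so acts nontrivially, contradicting the first assertion.
\end{proof}

\subsection{A Bounded Exhaustion}

\begin{prop}\label{prop psi}
Let $f$ be a Kodaira fibration. There is a smooth bounded plurisubharmonic function $\psi<0$ on $Y$ that is strictly plurisubharmonic outside a compact set and has $\{\psi\le t\}$ compact for all $t<0$.
\end{prop}

\begin{proof}
Fix a metric on $B$. In the situation of Lemma \ref{lem Levi}, with $\ell\geq1$, put
\[
p=|b'(0)|,\qquad v=|Z(\ell)|,\qquad m=\sup|\mu|,\qquad A=\frac12\int_0^\ell(Z'+\mu)\,dt,
\]
where the supremum is over the fibre. Thus $p$ and $v$ are the sizes of the horizontal and vertical parts of $y'(0)$. Also $m=m_0(b)p$, where $m_0$ is a continuous function on $B$. It has finitely many zeros because $f$ is not isotrivial. Below, $c$ and $C$ denote positive constants depending only on $f$ and $s$.

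Since $B$ is compact, we have $|V(0)|+|W(0)|\le Cp$ and $|(\nabla_\tau W)(0)|\le Cp^2$. Let
\[
I=\frac14\int_0^\ell|Z'+\mu|^2dt,\qquad J=\frac12\int_0^\ell|Z|^2dt.
\]
The Cauchy--Schwarz inequality, the Sobolev inequality on $[\ell-1,\ell]$, and direct integration of $Z'$ give, respectively,
\[
I\ge|A|^2/\ell,\qquad I+J\ge cv^2-Cp^2,\qquad|A|^2\le v^2+Cp^2+\ell^2m^2.
\]
By the first two inequalities, Lemma \ref{lem Levi} and \eqref{eq kappa}, for $0<\varepsilon<1$ we have
\[
L_{\tau\bar\tau}\ge(1-\varepsilon)|A|^2/\ell+\varepsilon cv^2+c\ell m^2-Cp^2.
\]
Fix $\varepsilon\le c/6$. For $\ell\ge6/c$, the third inequality improves this to
\[
L_{\tau\bar\tau}\ge(1+2\varepsilon)|A|^2/\ell+\tfrac12\varepsilon cv^2+\tfrac12c\ell m^2-C_1p^2.
\]

Choose a smooth function $h\ge0$ on $B$ with $h_{\tau\bar\tau}\ge(C_1+2)p^2$ near the zeros of $m_0$. For large $\ell$ we then have $\frac12c\ell m^2+h_{\tau\bar\tau}\ge(C_1+2)p^2$ over all of $B$. Put $r=L+h\circ f$. Since $r\ge\ell$ and $|r_\tau-A|\le Cp$, we obtain for large $\ell$
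\[
r_{\tau\bar\tau}\ge(1+\varepsilon)|r_\tau|^2/r+\tfrac12\varepsilon cv^2+p^2.
\]
This says that $-r^{-\varepsilon}$ is strictly plurisubharmonic outside a compact set. Take for $\psi$ a regularized maximum of $-r^{-\varepsilon}$ and a negative constant close to zero.
\end{proof}

\subsection{Square-Integrable Forms}

\begin{lem}\label{lem Runge}
Let $f$ be a Kodaira fibration. The square-integrable forms are dense in $H^0(Y,K_Y)$ for uniform convergence on compact sets.
\end{lem}

\begin{proof}
Let $\varpi\in H^0(Y,K_Y)$. Take $t_1<t_2<0$ with $\psi$ strictly plurisubharmonic on $\{\psi>t_1\}$, and a compactly supported smooth function $\chi$ equal to $1$ on $\{\psi\le t_2\}$.

The manifold $Y$ is complete K\"ahler. The H\"ormander--Demailly theorem \cite[Th\'eor\`eme 4.1]{Dem}, applied with the plurisubharmonic weight $k\psi$ for $k\geq1$, gives a $(2,0)$-form $w_k$ with $\db w_k=\db\chi\wedge\varpi$ and
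\[
\int_Y|w_k|^2e^{-k\psi}\le\int_Y|\db\chi|^2_{ki\partial\db\psi}\,|\varpi|^2e^{-k\psi}\le Ce^{-kt_2}.
\]
As $\psi$ is bounded, the holomorphic form $\chi\varpi-w_k$ is square-integrable. On $\{\psi<t_1\}$, its squared $L^2$-distance to $\varpi$ is at most $Ce^{-k(t_2-t_1)}$. Let $k\to\infty$ and then $t_1\to0$.
\end{proof}

\begin{thm}\label{thm dichotomy}
Let $f$ be a Kodaira fibration. Then exactly one of the alternatives {\rm(a)} and {\rm(b)} of Theorem \ref{thm A} holds.
\end{thm}

\begin{proof}
By Lemma \ref{lem basic}(4), $\Lambda$ has infinite image in $\mathrm{Aut}(\Gamma)$. If $Y$ contains a compact curve, then (a) holds by Lemma \ref{lem unique}.

Suppose that it contains none. The exhaustion $-1/\psi$ is strictly plurisubharmonic outside a compact set, so $Y$ is holomorphically convex by the theorem of Grauert and Narasimhan \cite{Nar}. Having no compact curves, $Y$ is Stein, and it is hyperconvex by Proposition \ref{prop psi}.

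The complex cohomology of a Stein manifold is computed by global holomorphic forms. Since $s\colon B\to Y$ is a homotopy equivalence, some holomorphic $2$-form has a nonzero period along $s$. By Lemma \ref{lem Runge}, so does a square-integrable one. Thus $\delta_\infty(s)>0$.
\end{proof}

\section{Approximation by Finite Coverings}\label{sect approx}

Throughout this section $f$ is a Kodaira fibration and a tower is fixed. Our aim is the following statement.

\begin{thm}\label{thm approx}
Every square-integrable holomorphic $2$-form $\varpi$ on $Y$ is a locally uniform limit of pullbacks of forms $\varpi_n\in H^0(X_n,K_{X_n})$ with $\|\varpi_n\|\le\|\varpi\|$.
\end{thm}

The difficulty is that we have no bound, uniform in $n$, for solutions of the $\db$-equation on $X_n$. We shall see that the unbounded part of a solution generates a small $G_n$-module, and that such a part disappears in the limit.

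\subsection{Convergence of Forms}
Consider coverings $M_\infty\to M_n$ of a compact Riemannian manifold such that every compact subset of $M_\infty$ embeds in $M_n$ for large $n$. We regard a compactly supported form on $M_\infty$ also as a form on $M_n$ for such $n$.

We say that forms $v_n$ on $M_n$ \emph{converge weakly} to $v$ if their $L^2$-norms are bounded and their pullbacks converge weakly to $v$ on compact sets. In that case $\|v\|\le\liminf\|v_n\|$. The convergence is \emph{strong} if moreover $\|v_n\|\to\|v\|$. Bounded sequences have weakly convergent subsequences, and every $L^2$-form is a strong limit of cutoffs of itself. If $v_n\to v$ strongly and $\alpha$ has compact support, then $\|v_n-\alpha\|\to\|v-\alpha\|$. Consequently the inner product of a weakly and a strongly convergent sequence converges to the inner product of the limits.

On a Riemann surface, let $P$ and $\bar P$ denote the orthogonal projections of $L^2$ one-forms onto holomorphic and antiholomorphic forms.

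\begin{lem}\label{lem Kazhdan}
Let $\Sigma_\infty$ be a connected infinite Galois covering of a compact Riemann surface of genus at least two. Let $\Sigma_n$ be its quotients by a decreasing sequence of normal subgroups of finite index of the deck group, with trivial intersection. Then $P$ and $\bar P$ preserve weak convergence and strong convergence.
\end{lem}

\begin{proof}
Let $k_{n,z}$ be the reproducing kernel of holomorphic $1$-forms on $\Sigma_n$ at a unit tangent vector at $z$, for $n\le\infty$. Kazhdan's theorem states that $\|k_{n,z}\|\to\|k_{\infty,z}\|$; see \cite[Appendix]{McM} for the universal covering and \cite{BSW} in general.

A weak limit $k$ of the $k_{n,z}$ is holomorphic and satisfies $\|k\|\le\|k_{\infty,z}\|$ and $\langle k,k_{\infty,z}\rangle=\|k_{\infty,z}\|^2$. So $k_{n,z}\to k_{\infty,z}$ strongly. If $v_n\to v$ weakly, then $Pv_n(z)=\langle v_n,k_{n,z}\rangle\to Pv(z)$. If the convergence is strong, then also $\|Pv_n\|^2=\langle Pv_n,v_n\rangle\to\|Pv\|^2$. Conjugation gives the result for $\bar P$.
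\end{proof}

\subsection{Flat Classes}
Let $\Delta\subset B$ be a coordinate disc, and choose a smooth trivialization of $X$ near $\overline\Delta$, with fibre $S$. Then $Y|_\Delta=\Delta\times\tilde S$, where $\tilde S$ is the universal covering of $S$. Each $b\in\Delta$ defines projections $P_b,\bar P_b$ on $L^2$ one-forms on $\tilde S$.

\begin{lem}\label{lem flat}
Let $v$ be a smooth closed $L^2$ one-form on $\tilde S$. If $\bar P_bv=0$ for almost all $b\in\Delta$, then $P_bv=0$ for all $b\in\Delta$.
\end{lem}

\begin{proof}
The spectrum of the Laplacian on functions on $\tilde S$ is bounded away from zero. By the Lax--Milgram theorem, $v=\alpha_b+dw_b$, where $\alpha_b$ is harmonic on $\D_b$ and $w_b\in W^{1,2}(\tilde S)$ depends smoothly on $b$. By continuity, every $\alpha_b$ is holomorphic. If one $\alpha_b$ vanishes, then $v\in dW^{1,2}$ and all of them vanish.

Write $v=dF_0$ and put $F(b,\cdot)=F_0-w_b$. This function is smooth on $Y|_\Delta$ by elliptic regularity, and it is holomorphic on the fibres. Its derivative along any smooth $\Gamma$-invariant vector field is square-integrable on each $\D_b$ for the hyperbolic area. In particular, $\bar\xi F=F_{\bar b}$ is a holomorphic function on $\D_b$ that is square-integrable for the hyperbolic area, so it vanishes. Thus $F$ is holomorphic on $Y|_\Delta$.

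Let $\mathcal F$ be the $\Gamma$-invariant space of all functions obtained in this way from forms satisfying the hypothesis. For $F,G\in\mathcal F$,
\[
dF\wedge dG=q\,dz\wedge db,\qquad q=F_z\,\xi G-G_z\,\xi F.
\]
The hyperbolic norm of $q\,dz$ is integrable on $\D_b$. In the unit disc this reads $\int|q|(1-|z|^2)^{-1}<\infty$, which forces the holomorphic function $q$ to vanish. So $dF\wedge dG=0$.

Suppose that some $F\in\mathcal F$ is nonconstant on the fibres. The meromorphic vector field $\partial_b-(F_b/F_z)\partial_z$ is then independent of the choice of such an $F$, and so it descends to $X|_\Delta$. It has poles, since the Kodaira--Spencer class does not vanish identically.

At a general point $y\in\D_b$ of its polar curve, the foliation defined by $dF$ is regular and tangent to the fibre. Near $y$, all elements of $\mathcal F$ are functions of one first integral, whose restriction to $\D_b$ is nonconstant and critical at $y$. Hence there is a germ $\sigma\ne\mathrm{id}$ of automorphism of $(\D_b,y)$ that preserves the restrictions of all elements of $\mathcal F$.

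Let $\mathcal F_b$ be the $L^2$-closure of $\{dF|_{\D_b}:F\in\mathcal F\}$. Evaluation, after division by common zeros, defines a $\Gamma$-equivariant holomorphic map $\Phi\colon\D_b\to\mathbb P(\mathcal F_b^*)$. The analytic set
\[
\mathcal R=\{(z,z')\in\D_b\times\D_b:\Phi(z)=\Phi(z')\}
\]
contains the diagonal and the graph of $\sigma$.

Represent $\Phi(z)$ by a unit vector $k_z\in\mathcal F_b$. For $z$ in a compact fundamental set these vectors form a relatively compact subset of $L^2$. So $\langle k_z,\gamma k_{z'}\rangle\to0$ uniformly on that set as $\gamma\to\infty$ in $\Gamma$. It follows that $\mathcal R/\Gamma$ is compact, and that $(\D_b\times\D_b)/\Gamma$ contains two compact curves. But this surface is the limit covering of the diagonal section of $X_b\times X_b\to X_b$, and we have contradicted Lemma \ref{lem unique}.
\end{proof}

\subsection{The Hodge Bundles}
Let $E_n=R^1f_{n*}\mathcal O$. We identify $E_{n,b}$ with the space of antiholomorphic $1$-forms on $X_{n,b}$, equipped with the $L^2$-norm. An $E_n$-valued $(0,1)$-form on $B$ is then a $(0,2)$-form on $X_n$ with the same norm, and $\bar P$ acts fibrewise on $(0,2)$-forms.

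The Gauss--Manin derivative of a section $u$ of $E_n$ decomposes as
\[
\nabla^{GM}u=D'u+\db u+\theta^*u.
\]
Here $D=D'+\db$ is the Chern connection of $E_n$, and $\theta^*u$ is a $(0,1)$-form with values in $H^{1,0}$. Stokes' theorem for the flat indefinite Hermitian form gives $\|D'u\|^2+\|\theta^*u\|^2=\|\db u\|^2$. Therefore
\begin{equation}\label{eq Bochner}
\|Du\|^2\le\|\nabla^{GM}u\|^2=2\|\db u\|^2.
\end{equation}

Let $\tilde u$ be the $(0,1)$-form on $X_n$ that restricts to $u$ on the fibres and vanishes on $\bar\xi$. From now on all constants are independent of $n$.

\begin{lem}\label{lem Leray}
For a Lipschitz section $u$ of $E_n$, we have $\bar P\db\tilde u=\db u$ and $\|\db\tilde u\|\le\|\db u\|+C\|u\|$. For every smooth $(0,1)$-form $\eta$ on $X_n$, there is a smooth section $u$ with $\bar P\db\eta=\db u$.
\end{lem}

\begin{proof}
The restriction $\beta$ of $\iota_{\bar\xi}d\tilde u$ to a fibre is closed and represents $\nabla^{GM}_{\bar b}u$. Its $(0,1)$-part is $\iota_{\bar\xi}\db\tilde u$, which gives the first identity. Its $(1,0)$-part is $\bar\mu u$. If $dw$ is the exact part of $\beta$, then $\|\db w\|=\|\partial w\|\le\|\bar\mu u\|$ on the fibre. This gives the estimate.

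By the fibrewise Hodge decomposition, $\eta=\tilde u+\db w_1+w_2\,d\bar b$ for some $u,w_1,w_2$. Since $\bar P$ kills $\db(w_2\,d\bar b)$, the last assertion follows.
\end{proof}

The deck groups of the coverings $X_{n,b}\to X_b$ form a local system of groups on $B$ with fibre $G_n$. They act unitarily on $E_n$ and commute with the connections. To $u\in E_{n,b}$ we attach the equivariant linear map
\[
U_u\colon\ell^2(G_n)\to E_{n,b},\qquad \mathbf 1_\gamma\mapsto\gamma u.
\]
Its Hilbert--Schmidt norm is $N_n^{1/2}|u|$. Let $\nu_R(u)\in[0,1]$ be the number of singular values of $U_u$ greater than $R$, divided by $N_n$.

\begin{lem}\label{lem tight}
Let $u_n$ be smooth sections of $E_n$ with $\|\db u_n\|$ bounded. Then
\[
\lim_{R\to\infty}\limsup_{n\to\infty}\int_B\nu_R(u_n(b))=0.
\]
\end{lem}

\begin{proof}
It suffices to work over a disc $\Delta$ as above. For $b\in\Delta$, define a $G_n$-equivariant operator $Q_{n,b}\ge0$ on $E_{n,b}$ by
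\[
\langle Q_{n,b}v,v\rangle=\int_\Delta\|P_{b'}v\|^2\,db'.
\]
Here the trivialization is used to view $v$ as a closed form on $X_{n,b'}$, and $db'$ is the area measure. The Hodge norms at different points of $\Delta$ are equivalent uniformly in $n$, and $P_{b'}u_n(b')=0$. So the Poincar\'e inequality and \eqref{eq Bochner} give
\begin{equation}\label{eq Poincare}
\int_\Delta\langle Q_{n,b}u_n(b),u_n(b)\rangle\,db\le C\int_\Delta\int_\Delta\big|[u_n(b)]-[u_n(b')]\big|^2db\,db'\le C.
\end{equation}

Let $F_{n,b}(\varepsilon)$ be the spectral subspace of $Q_{n,b}$ for $[0,\varepsilon]$, and put $d_n(b,\varepsilon)=\dim F_{n,b}(\varepsilon)/N_n\le g$. We claim that for every $b$,
\begin{equation}\label{eq dim}
\lim_{\varepsilon\to0}\limsup_{n\to\infty}d_n(b,\varepsilon)=0.
\end{equation}
Otherwise, along a subsequence, $d_n(b,\varepsilon_n)\ge d>0$ with $\varepsilon_n\to0$. The sum of the squared pointwise norms of an orthonormal basis of $F_{n,b}(\varepsilon_n)$ is $G_n$-invariant and has integral at least $dN_n$. Hence this space contains a unit vector $v_n$ whose pointwise norm is bounded below at some point of a fixed compact fundamental set in $\D_b$.

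A subsequence of the $v_n$ converges weakly to a nonzero antiholomorphic $L^2$-form $v$ on $\D_b$. Along a further subsequence, $\|P_{b'}v_n\|\to0$ for almost every $b'$. Lemma \ref{lem Kazhdan} gives $P_{b'}v=0$ for these $b'$. This contradicts Lemma \ref{lem flat} applied to $\bar v$, and proves \eqref{eq dim}.

Now write $u_n(b)=u'+u''$, with $u'\in F_{n,b}(\varepsilon)$ and $u''$ orthogonal to that space. The rank of $U_{u'}$ is at most $N_nd_n(b,\varepsilon)$, while $\varepsilon|u''|^2\le\langle Q_{n,b}u_n,u_n\rangle$. By the min-max principle,
\[
\nu_R(u_n(b))\le d_n(b,\varepsilon)+\frac{\langle Q_{n,b}u_n(b),u_n(b)\rangle}{\varepsilon R^2}.
\]
Integrate over $\Delta$, and let $n\to\infty$, then $R\to\infty$, then $\varepsilon\to0$. The result follows from \eqref{eq Poincare}, \eqref{eq dim} and Fatou's lemma.
\end{proof}

\subsection{Truncation}

\begin{prop}\label{prop orth}
Let $\eta_n$ be smooth $(0,1)$-forms on $X_n$ such that $\db\eta_n$ converges weakly to $\zeta$. Then $\langle\zeta,\bar\varpi\rangle=0$ for every square-integrable holomorphic $2$-form $\varpi$ on $Y$.
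\end{prop}

No bound on $\eta_n$ is assumed.

\begin{proof}
Apply $\bar P$ fibrewise to a sequence of cutoffs of $\bar\varpi$. By Lemma \ref{lem Kazhdan} and dominated convergence on $B$, we get fibrewise antiholomorphic $(0,2)$-forms $\omega_n$ on $X_n$ converging strongly to $\bar\varpi$. By Lemma \ref{lem Leray}, there are smooth sections $u_n$ with $\db u_n=\bar P\db\eta_n$. The norms $\|\db u_n\|$ are bounded, and we must show that $\langle\db u_n,\omega_n\rangle\to0$.

\emph{Step 1}: Suppose that $v_n$ are Lipschitz sections of $E_n$ with $\|v_n\|+\|\db v_n\|$ bounded. By Lemma \ref{lem Leray}, along a subsequence $\tilde v_n$ and $\db\tilde v_n$ converge weakly to $L^2$-forms $\tilde v$ and $\db\tilde v$ on $Y$. Then
\[
\langle\db v_n,\omega_n\rangle=\langle\db\tilde v_n,\omega_n\rangle\longrightarrow\int_Y\db\tilde v\wedge\varpi=\int_Yd(\tilde v\wedge\varpi)=0.
\]
The last equality is Stokes' theorem on the complete manifold $Y$, for an integrable form with integrable differential. As the argument applies to every subsequence, the whole sequence tends to zero.

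\emph{Step 2}: Fix $R>0$. For a linear map $U$ between Hermitian spaces, let $T_R(U)$ be obtained by replacing each singular value $\sigma$ by $\min(\sigma,R)$. This is the nearest point to $U$, in Hilbert--Schmidt norm, of the convex set of maps with operator norm at most $R$. So $T_R$ is $1$-Lipschitz for that norm, and it commutes with unitary maps on both sides.

It follows that $T_R(U_{u_n})$ is $G_n$-equivariant, and hence equals $U_{v_n}$ for a Lipschitz section $v_n$ of $E_n$ over $B$. Computing in parallel frames along paths, we find
\[
|v_n|\le R,\qquad|Dv_n|\le|Du_n|\quad\text{almost everywhere}.
\]
By \eqref{eq Bochner}, Step 1 applies to $v_n$. Moreover, $w_n=u_n-v_n$ satisfies $\|\db w_n\|\le C$, with $C$ independent of $R$.

\emph{Step 3}: The map $U_{w_n}$ has rank $N_n\nu_R(u_n)$. At almost every point of the set where a Lipschitz family of matrices has rank $k$, its derivative is tangent to the complex manifold of matrices of rank $k$. Such tangent vectors have rank at most $2k$. Therefore $U_{\db w_n}$ has rank at most $2N_n\nu_R(u_n)$ almost everywhere.

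Let $\alpha$ be a smooth compactly supported $(0,2)$-form on $Y$, and define $U_\alpha$ on each fibre by $\mathbf 1_\gamma\mapsto\gamma\alpha$. The translates of the support of $\alpha$ have bounded overlap, so the operator norm of $U_\alpha$ is at most a constant $M_\alpha$. On almost every fibre,
\[
|\langle\db w_n,\alpha\rangle_{X_{n,b}}|=N_n^{-1}\big|\mathrm{tr}(U_\alpha^*U_{\db w_n})\big|\le M_\alpha\sqrt{2\nu_R(u_n(b))}\,|\db w_n(b)|.
\]
Integrating over $B$ and using Step 2, we obtain
\[
\limsup_n|\langle\db u_n,\omega_n\rangle|\le C\|\bar\varpi-\alpha\|+CM_\alpha\Big(\limsup_n\int_B\nu_R(u_n)\Big)^{1/2}.
\]
By Lemma \ref{lem tight}, the last term tends to zero as $R\to\infty$. Finally let $\alpha$ tend to $\bar\varpi$ in $L^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm approx}]
Choose smooth cutoff functions $0\le\chi_n\le1$ tending to $1$, such that the support of $\chi_n$ embeds in $X_n$. The Hodge decomposition on $X_n$ gives $\chi_n\bar\varpi=\bar\varpi_n+\db\eta_n$, with $\varpi_n$ holomorphic and $\|\varpi_n\|\le\|\varpi\|$.

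Let $\varpi'$ be the limit of a subsequence of the $\varpi_n$. It is holomorphic and square-integrable. By Proposition \ref{prop orth}, applied to the corresponding subtower, $\bar\varpi-\bar\varpi'$ is orthogonal to itself. Hence $\varpi'=\varpi$.
\end{proof}

\section{The Nonabelian Lefschetz Theorem}\label{sect main}

We now prove the main theorems. Kodaira fibrations are settled by the two preceding sections. Isotrivial families need a separate argument, and a general base is reduced to curves.

\subsection{Kodaira Fibrations}\label{subsect Kodaira}

\begin{proof}[Proof of Theorem \ref{thm A}]
Holomorphic $2$-forms of norm at most one on the $X_n$ subconverge locally uniformly to such a form on $Y$. Hence $\limsup\delta_n(s)\le\delta_\infty(s)$. Theorem \ref{thm approx} gives $\liminf\delta_n(s)\ge\delta_\infty(s)$. The alternative is Theorem \ref{thm dichotomy}.
\end{proof}

\subsection{Isotrivial Families}

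\begin{prop}\label{prop iso}
Let $f$ be isotrivial over a curve $B$, and suppose that all $[s_n]$ have type $(1,1)$. Then $Y\to B$ has a holomorphic section.
\end{prop}

\begin{proof}
Here $Y$ is a flat disc bundle. If $\Lambda$ has finite image in $\mathrm{Aut}(\Gamma)$, the holonomy is finite and has a fixed point, which gives a section. Otherwise it suffices, by Lemma \ref{lem unique}, to find a compact curve in $Y$.

After a finite \'etale base change we may therefore assume that $X=B\times\Sigma$, and that $s$ is the graph of a map $\phi\colon B\to\Sigma=\D/\Gamma$ with $\Lambda_0=\phi_*\Lambda\ne1$. We use the fact that a graph has class of type $(1,1)$ exactly when pullback on $H^1$ preserves Hodge types.

Suppose that $\Lambda_0$ is cyclic, generated by $\gamma$. Choose $n$ with $\gamma\notin\Gamma_n$, and put $\Sigma'=\D/\Lambda_0\Gamma_n$. The element $\gamma$ survives in a cyclic quotient of $\pi_1(\Sigma')$, so it is nonzero in the torsion-free group $H_1(\Sigma',\mathbb Z)$. Thus the lift $B\to\Sigma'$ of $\phi$ has rank one on $H^1$. But the class of its graph is the direct image of $[s_n]$, and a morphism of Hodge structures of weight one has even rank. So $\Lambda_0$ is not cyclic. It is then non-amenable and has no fixed point in the closed unit disc.

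Let $\hat B\to B$ be the covering with group $\Lambda_0$, and let $F\colon\hat B\to\D\subset\C$ be the equivariant lift of $\phi$. It induces maps $\phi_n$ from $B_n=\hat B/(\Lambda_0\cap\Gamma_n)$ to $\Sigma_n=\D/\Gamma_n$. The graph of $\phi_n$ is the base change of $s_n$ to $B_n$, so $\phi_n^*$ preserves Hodge types.

By Lemma \ref{lem Kazhdan}, there are holomorphic forms $\alpha_n$ on $\Sigma_n$ converging weakly to $dz$. The forms $\phi_n^*\alpha_n$ have bounded $L^2$-norms, by the mean value inequality and because the deck group of $B_n$ injects into $G_n$. So they converge weakly to $dF$. Since $\bar P\phi_n^*\alpha_n=0$, Lemma \ref{lem Kazhdan} on $\hat B$ gives $\bar P\,dF=0$.

By Brooks' theorem \cite{Brooks}, the spectrum of the Laplacian on functions on the non-amenable covering $\hat B$ is bounded away from zero. Hence $F=H+w$, with $w\in W^{1,2}(\hat B)$ and $dH$ a harmonic $L^2$-form. As $\bar P\,dF=0$, the function $H$ is holomorphic. The Laplacian of $w$ equals that of $F$, which is bounded. So $w$ is Lipschitz by elliptic estimates, and being square-integrable it tends to zero at infinity.

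The maximum principle now gives $|H|\le1$. For $\gamma\in\Lambda_0$, the holomorphic function $H\circ\gamma-\gamma\circ H$ tends to zero at infinity, so it vanishes. Since $\Lambda_0$ has no fixed point, $H$ is not constant and takes values in $\D$. This equivariant map is a holomorphic section of $Y$.
\end{proof}

\subsection{Bases of Any Dimension}\label{subsect base}

\begin{proof}[Proof of Theorem \ref{thm B}: equivalence of {\rm(1)}, {\rm(2)}, {\rm(3)}, and uniqueness]
Functoriality of Hodge theory gives (1)$\Rightarrow$(3). For (3)$\Rightarrow$(2), let $\mathbb V$ be the direct image of the constant sheaf on $X_n$, and compose $s^*$ with the map $s^*\mathbb V\to\C$ defined by $s_n$. We find that $s_n^*$ preserves Hodge types, so $[s_n]$ has type $(1,1)$.

Assume (2). If $\Lambda$ acts trivially on $\Gamma$, we conclude by Lemma \ref{lem basic}(4). Suppose that it acts nontrivially. When $B$ is a curve, existence follows from Theorem \ref{thm A} or Proposition \ref{prop iso}, and uniqueness from Lemma \ref{lem unique}.

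Let $d=\dim B\ge2$. A general linear projection $B\dashrightarrow\mathbb P^{d-1}$ gives a family of smooth curves $B_t\subset B$, parametrized by a dense open set $T\subset\mathbb P^{d-1}$, whose total space is birational to $B$. By the Lefschetz hyperplane theorem, $\pi_1(B_t)\to\Lambda$ is onto. By the curve case, each $X|_{B_t}$ has exactly one algebraic section homotopic to $s|_{B_t}$.

The relative scheme of sections over $T$ has countably many irreducible components, and being homotopic to $s|_{B_t}$ is a locally constant condition on it. The union of the components satisfying this condition maps bijectively to $T$. One of them therefore dominates $T$ and, with its reduced structure, is birational to $T$. This gives a rational section of $f$.

Since $B$ is smooth and the fibres of $f$ contain no rational curves, the rational section is a morphism \cite[Corollary 1.5]{KM}. Its splitting is conjugate to that of $s$ on $\pi_1(B_t)$, hence on $\Lambda$. Uniqueness follows by restriction to the curves $B_t$.
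\end{proof}

\subsection{The Action of $\C^*$}\label{subsect Cstar}
We use the following facts from \cite[\S\S3, 4, 6]{Simp92}. The $\C^*$-action on $\pi_1^{\rm alg}$ is functorial for pointed morphisms. A polarized complex variation of Hodge structure $\mathbb V$ on a smooth projective variety $M$ extends, through its Hodge grading, to a representation of $\pi_1^{\rm alg}(M)\rtimes\C^*$. The weight spaces of the resulting action on $H^1(\pi_1^{\rm alg}(M),\mathbb V)=H^1(M,\mathbb V)$ are the Hodge components.

\begin{proof}[Proof of Theorem \ref{thm B}: condition {\rm(4)}]
Functoriality gives (1)$\Rightarrow$(4). Assume (4). The homomorphism $\pi_1^{\rm alg}(X_n)\to\pi_1^{\rm alg}(X)$ is injective and equivariant, so $s_{n*}$ is equivariant too. Put $\mathbb H=R^1f_{n*}\C$. Then
\[
s_n^*\colon H^1(X_n,f_n^*\mathbb H^\vee)\to H^1(B,\mathbb H^\vee)
\]
preserves Hodge types.

The Leray spectral sequence of $f_n$ degenerates and is compatible with Hodge structures. So there is a class $\vartheta\in H^1(X_n,f_n^*\mathbb H^\vee)$ of type $(0,0)$ that restricts to the identity of $\mathbb H$ on the fibres. Its square $\vartheta^2\in H^2(X_n,\C)$, formed with the polarization, has type $(1,1)$ and is nonzero on the fibres. Again by the Leray spectral sequence, the map
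\[
(a_0,a_1,a_2)\longmapsto f_n^*a_0+f_n^*a_1\cup\vartheta+f_n^*a_2\cup\vartheta^2
\]
from $H^*(B,\C)\oplus H^*(B,\mathbb H)\oplus H^*(B,\C)(-1)$ to $H^*(X_n,\C)$ is onto. It preserves Hodge types, and so does its composite with $s_n^*$, because $s_n^*\vartheta$ has type $(0,0)$. Hence $s_n^*$ preserves Hodge types on $H^*(X_n,\C)$, which gives (2).
\end{proof}

\section{Applications}\label{sect appl}

\subsection{Maps to a Curve}

\begin{cor}
Let $\phi\colon B\to\Sigma$ be a continuous map from a connected smooth projective variety to a smooth projective curve of genus at least two. Then $\phi$ is homotopic to a morphism if and only if, for every finite \'etale covering $\Sigma'\to\Sigma$, the pullback $H^1(\Sigma',\C)\to H^1(B\times_\Sigma\Sigma',\C)$ preserves Hodge types.
\end{cor}

\begin{proof}
The condition is clearly necessary. Conversely, let $s$ be the graph of $\phi$ and put $\Sigma_n=\D/\Gamma_n$. The product $(B\times_\Sigma\Sigma_n)\times\Sigma_n$ is a finite \'etale covering of $X_n$, on which $[s_n]$ becomes the class of the graph of $B\times_\Sigma\Sigma_n\to\Sigma_n$. Since $H^2(\Sigma_n)$ is spanned by products of classes of degree one, the hypothesis implies that this class has type $(1,1)$. Now apply Theorem \ref{thm B}.
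\end{proof}

\subsection{Punctured Fibres}
Let $X\to B$ be a smooth projective family of curves of any genus. Let $\boldsymbol D\subset X$ be a divisor, \'etale over $B$, such that $U=X\setminus\boldsymbol D$ has hyperbolic fibres. For a neighbourhood $(U',s')$ of a continuous section $s$ of $U$, let $X'$ be the normalization of $X$ in $U'$. It is smooth over $B$, since near $\boldsymbol D$ the covering has the form $(z,b)\mapsto(z^e,b)$. On each fibre, these coverings encode the local systems with finite monodromy. In the correspondence of \cite{HKSZ}, such local systems give parahoric torsors with rational weights and zero Higgs field.

\begin{cor}
Suppose that $[s']\in H^2(X',\mathbb Z)$ has type $(1,1)$ for every neighbourhood of $s$. Then there is an algebraic section $\sigma$ of $X$ that lifts to every $X'$, with a lift homotopic to $s'$ in $X'$. Either $\sigma(B)\subset U$ or $\sigma(B)\subset\boldsymbol D$.
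\end{cor}

\begin{proof}
Take a tower $U_n$ dominating all neighbourhoods, with compactifications $X_n$. The ramification indices along $\boldsymbol D$ tend to infinity, so the fibres of $X_n$ have genus at least two for large $n$.

By Theorem \ref{thm B}, the set $S_n$ of algebraic sections of $X_n$ homotopic to $s_n$ is nonempty. Evaluation at a point of $B$ identifies it with a point or with a whole fibre. The inverse limit of these compact spaces is nonempty, and any element of it gives $\sigma$.

We have $\sigma^*[\boldsymbol D]=s^*[\boldsymbol D]=0$. If $\sigma(B)\not\subset\boldsymbol D$, then $\sigma^*\boldsymbol D$ is an effective divisor with trivial class, so it is empty.
\end{proof}

\subsection{Semiregularity}
The last application is an infinitesimal counterpart of Theorem \ref{thm A}. It concerns the semiregularity map of \cite{Bloch}.

\begin{cor}
Let $s$ be an algebraic section of a Kodaira fibration, with normal bundle $\mathcal N$. In every tower, the semiregularity map $H^1(B,\mathcal N)\to H^2(X_n,\mathcal O)$ of $s_n(B)$ is injective for large $n$.
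\end{cor}

\begin{proof}
The dual map is the restriction $H^0(X_n,K_{X_n})\to H^0(B,s^*K_X)$. By Proposition \ref{prop psi} and Lemma \ref{lem unique}, the Remmert reduction of $Y$ contracts exactly the curve $s(B)$. So $-s(B)$ is relatively ample, and relative Kodaira vanishing gives $H^1(Y,K_Y(-s(B)))=0$.

Thus $H^0(Y,K_Y)\to H^0(B,s^*K_X)$ is onto. The target is finite-dimensional, so Lemma \ref{lem Runge} and Theorem \ref{thm approx} show that the restriction from $X_n$ is onto for large $n$.
\end{proof}

\end{document}
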